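\documentclass[12pt,letterpaper]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,setspace}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\Omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\zb}{\overline{z}}
\newcommand{\ve}{\mathbf{e}}
\title[Pseudoconvex domains with continuous boundary]{Hyperconvexity and
essential norm estimates on pseudoconvex domains with continuous boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that every bounded pseudoconvex domain in $\C^n$ whose boundary is
locally the graph of a continuous function is hyperconvex. We also show that
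a complex hypersurface in such a boundary forces a positive lower bound for
the essential norm of the $\dbar$-Neumann operator.
\end{abstract}
\maketitle

For a bounded domain $\D\subset\C^n$ we write $\delta(z)$ for the distance
from $z\in\D$ to the boundary $b\D$. The domain is called
\textit{hyperconvex} if it carries a continuous plurisubharmonic function
$\varrho<0$ such that $\varrho(z)\to0$ as $\delta(z)\to0$. Hyperconvex domains
are the natural setting for pluripotential theory, as regular domains are for
classical potential theory. They are pseudoconvex, but the punctured disc and
the Hartogs triangle show that the converse needs an assumption on the
boundary.

The assumption has been weakened several times. Diederich and Forn\ae{}ss
\cite{DF77} proved that bounded pseudoconvex domains with $C^2$ boundary are
hyperconvex. Kerzman and Rosay \cite{KR81} treated $C^1$ boundaries and
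Demailly \cite{Dem87} Lipschitz boundaries. In the Lipschitz case Harrington
\cite{Har08} found an exhaustion comparable to $-\delta^{\gamma}$ for some
$\gamma>0$. Avelin, Hed, and Persson \cite{AHP15} reached log-Lipschitz
boundaries, and Chen \cite{Chen21} reached H\"older boundaries. Each of these
results restricts the modulus of continuity of the boundary. To our knowledge
it has remained open whether continuity alone is enough. The main purpose of
this paper is to prove that it is.

Our starting point is a method from a different subject.
\v{C}u\v{c}kovi\'c and \c{S}ahuto\u{g}lu \cite{CS15} bound the essential norm
of the $\dbar$-Neumann operator from below by placing inside the domain a
product $M\times W$ of a complex manifold and a planar wedge. Their estimate
then comes from a power function on the wedge. Below a continuous graph there
may be no wedge, and only a segment survives. We show that this degenerate
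product can still be used. Around the segment there is a largest ellipse that
stays in the domain and has the endpoints as foci. Its size, measured by the
Green function of the slit plane, is a positive plurisuperharmonic function on
$M$. When $M$ is an open piece of $\D$, this gives hyperconvexity. When $M$ is
a translate of a complex hypersurface in $b\D$, it gives products on which the
argument of \cite{CS15} can be run.

Several ingredients are classical. The statement about ellipses
(Lemma \ref{LemEllipse}) is a variant of Hartogs' theorem on radii of
convergence. It is closely related to the cross theorem of Bernstein and
Siciak \cite{Sic69} and to S\l{}odkowski's analytic set-valued functions
\cite{Slo81}. Translations in the direction of the graph are used in
\cite{Dem87,Chen21}, and gluing by maxima goes back to \cite{Ric68,KR81}.

The next section states the results on hyperconvexity, Theorems \ref{ThmMain}
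and \ref{ThmTaut}. The section after it contains Theorem \ref{ThmNeumann} on
the $\dbar$-Neumann operator. All proofs are in the last section.

\section*{The Main Result}

We write $z=(z',z_n)$, $\hat z=(z',\im z_n)\in\mathbb{R}^{2n-1}$, and
$\ve=(0,\ldots,0,1)$. We say that $\D$ is a \textit{subgraph} at $p\in b\D$ if,
after a translation taking $p$ to $0$ and a unitary change of coordinates,
there are $a,b>0$ and a function $\varphi:\{|\hat z|<a\}\to[-b,b]$ such that
\[\D\cap V=\{z\in V:\re z_n<\varphi(\hat z)\},\quad\text{where }
V=\{|\hat z|<a,\ |\re z_n|<2b\}.\]
We call $V$ a \textit{chart} and put
\[V'=\{|\hat z|<a/2,\ |\re z_n|<3b/2\}.\]
The boundary is \textit{continuous at $p$} if $\varphi$ can be chosen
continuous, and $\D$ has \textit{continuous boundary} if this holds at every
boundary point. This is the usual notion, since a unitary map takes any unit
vector to $\ve$.

If $\D$ is bounded and has continuous boundary, then finitely many sets $V_j'$
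with continuous $\varphi_j$ cover $b\D$. A \textit{modulus of continuity of}
$b\D$ is a nondecreasing function $\omega$, with $\omega(t)\to0$ as $t\to0$,
such that $|\varphi_j(x)-\varphi_j(y)|\leq\omega(|x-y|)$ for all charts of
some such cover. One always exists, after shrinking the charts.

\begin{theorem}\label{ThmMain}
Let $\D$ be a bounded pseudoconvex domain in $\C^n$ with continuous boundary,
and let $\omega$ be a modulus of continuity of $b\D$.
\begin{itemize}
\item[i.] The domain $\D$ is hyperconvex.
\item[ii.] Let $t_0,t_1,\ldots$ be positive numbers with
$t_{k+1}+\omega(t_{k+1})\leq t_k/16$. Then there are $C>0$, $0<\theta<1$, and a
negative continuous plurisubharmonic function $\varrho$ on $\D$ such that
\begin{equation}\label{EqnRate}
C^{-1}\theta^k\leq-\varrho(z)\leq C\theta^k
\quad\text{whenever } t_{k+1}\leq\delta(z)<t_k.
\end{equation}
\item[iii.] Every boundary point has a neighborhood $U$ carrying a function
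$u$ that is negative and plurisubharmonic on $U\cap\D$, vanishes on
$U\setminus\D$, and satisfies
\[|u(z)-u(\zeta)|\leq C\sqrt{|z-\zeta|+\omega(|z-\zeta|)}
\quad\text{for } z,\zeta\in U.\]
\end{itemize}
\end{theorem}

For a Lipschitz boundary $t_k$ can be a geometric sequence, and ii. recovers
Harrington's bounds. For a H\"older boundary of exponent $\alpha$ one can take
$t_k=\exp(-A(2/\alpha)^k)$ with $A$ large. Then $-\varrho$ is comparable near
$b\D$ to a negative power of $|\log\delta|$. The decay obtained in
\cite{Chen21} is also logarithmic. Locally, iii. replaces the logarithm by a
power.

\begin{corollary}\label{CorHolder}
Let $\D$ be a bounded pseudoconvex domain with H\"older boundary of exponent
$0<\alpha\leq1$. Then every boundary point has a neighborhood $U$ such that
$U\cap\D$ carries a negative plurisubharmonic function which is H\"older
continuous of exponent $\alpha/2$ and tends to zero on $U\cap b\D$.
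\end{corollary}

The method also applies to discontinuous graphs. Recall that a bounded domain
$\D$ is \textit{taut} if every locally uniform limit of holomorphic maps from
the unit disc into $\D$ has its image either in $\D$ or in $b\D$. By the
maximum principle, hyperconvex domains are taut.

\begin{theorem}\label{ThmTaut}
Let $\D$ be a bounded pseudoconvex domain in $\C^n$ that is a subgraph at each
boundary point. Then $\D$ is hyperconvex if and only if it is taut.
\end{theorem}

\begin{remark}
Continuity cannot be weakened to semicontinuity in Theorem \ref{ThmMain}.
Suppose that in a chart $\D\subset\C^2$ is given by $\re z_2<-\phi(z_1)$, where
$\phi$ is bounded, subharmonic, and discontinuous at $0$. There are
$\lambda_k\to0$ and $\ep>0$ with $\phi(\lambda_k)\leq\phi(0)-\ep$. For small
$\ep$ the discs $\{\lambda_k\}\times\{|z_2+\phi(0)|<\ep\}$ lie in $\D$, and
their limit meets both $\D$ and $b\D$. So $\D$ is not taut.

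The square root in iii. cannot be replaced by a higher power either. On a
planar wedge of opening $\beta<2\pi$, comparison with harmonic measure shows
that every negative subharmonic function satisfies $-u\geq c\,\delta^{\pi/\beta}$
on the axis near the vertex. The exponent $\pi/\beta$ tends to $1/2$ as
$\beta\to2\pi$.
\end{remark}

\section*{Application to the $\dbar$-Neumann Operator}

Let $N_q$ be the $\dbar$-Neumann operator on the square integrable
$(0,q)$-forms of a bounded pseudoconvex domain (see \cite{StraubeBook}). Its
essential norm $\|N_q\|_e$ is its distance to the compact operators.

Catlin showed that an analytic disc in the boundary of a smooth bounded
pseudoconvex domain in $\C^2$ prevents compactness of $N_1$. Fu and Straube
\cite[Proposition 9]{FS01} proved this for Lipschitz boundaries. Some
regularity is needed, because $N_1$ is compact on the ball with a complex line
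removed. For complex hypersurfaces in smooth boundaries in $\C^n$ see
\cite{SS06} and \cite[Theorem 4.21]{StraubeBook}. Lower bounds for the
essential norm on convex domains and worm domains were given in \cite{CS15}.
The next theorem shows that here too continuity is enough, with a bound that
does not depend on the modulus of continuity.

\begin{theorem}\label{ThmNeumann}
Let $\D$ be a bounded pseudoconvex domain in $\C^n$ with diameter $\tau_{\D}$,
and let $1\leq q\leq n-1$.
\begin{itemize}
\item[i.] If $b\D$ contains a complex manifold $M$ of dimension $n-1$ and is
continuous at some point of $M$, then $N_q$ is not compact.
\item[ii.] Let $V$ be a chart with $\varphi$ continuous. Assume that
$b\D\cap V'$ contains the graph $z_n=\psi(z')$ of a holomorphic function over
a ball of radius $r$ in $\C^{n-1}$, and that $|\partial\psi|\leq L$. Then
\[\|N_q\|_e\geq\frac{c_n}{(1+L)^2}\,\frac{r^{2n}}{\tau_{\D}^{2n-2}},\]
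where $c_n>0$ depends only on $n$.
\end{itemize}
\end{theorem}

For $n=2$ the bound has the form $r^4/\tau_{\D}^2$ found in
\cite[Corollary 1]{CS15} for convex domains with $C^1$ boundary. The
assumption on the dimension of $M$ cannot be dropped. Wang, Yuan, and Zhang
\cite{WYZ26} have constructed a smooth bounded pseudoconvex domain in $\C^3$
with a disc in its boundary and with $N_1$ compact.

\section*{Proofs}

We begin in one variable. For $\ell>0$ define $g_\ell:\C\to[0,\infty)$ and the
entire function $J_\ell$ by
\[\cosh g_\ell(w)=\frac{|w|+|w+\ell|}{\ell},\qquad
J_\ell(\xi)=\frac{\ell}{2}(\cosh\xi-1).\]
Thus $g_\ell$ is the Green function of $\C\setminus[-\ell,0]$ with pole at
infinity. It vanishes exactly on $[-\ell,0]$, and its other level sets are the
ellipses with foci $-\ell$ and $0$.

\begin{lemma}\label{LemGreen}
Let $\ell>0$.
\begin{itemize}
\item[i.] For $s\geq0$, $J_\ell$ maps the line $\re\xi=s$ onto the set
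$\{g_\ell=s\}$.
\item[ii.] $|g_\ell(w_1)-g_\ell(w_2)|\leq2\sqrt{|w_1-w_2|/\ell}$ for all
$w_1,w_2\in\C$.
\item[iii.] If $g_\ell(w)\leq1$, then
$\operatorname{dist}(w,[-\ell,0])\leq\ell g_\ell(w)$. In particular
$|w|\leq2\ell$.
\item[iv.] $\ell g_\ell(w)\leq2|w+\ell/2|$ for all $w\in\C$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $\cosh$ is even and surjective, every $w$ equals $J_\ell(\xi)$ for some
$\xi=s+iy$ with $s\geq0$. The identity $|\cosh\xi\pm1|=\cosh s\pm\cos y$ gives
$g_\ell(w)=s$, which proves i. For $s_1\geq s_2\geq0$ we have
$\cosh s_1-\cosh s_2\geq(s_1-s_2)^2/2$. Since $\cosh g_\ell$ has Lipschitz
constant at most $2/\ell$, we get ii. Next, $J_\ell(iy)\in[-\ell,0]$ and
\[|w-J_\ell(iy)|=\frac{\ell}{2}\,\big|(\cosh s-1)\cos y+i\sinh s\sin y\big|
\leq\frac{\ell}{2}\sinh s.\]
The right side is at most $\ell s$ when $s\leq1$, which proves iii. Finally,
$2|w+\ell/2|=\ell|\cosh\xi|\geq\ell\sinh s\geq\ell s$.
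\end{proof}

For a bounded domain $\D$ and $z\in\C^n$ we put
\[s_\ell(z)=\min\{g_\ell(w):z+w\ve\notin\D\},\qquad
d(z)=\min\{|w|:z+w\ve\notin\D\},\]
where $w$ ranges over $\C$. The minima are attained, and both functions vanish
outside $\D$. We have $d\geq\delta$ on $\D$. The next lemma needs no boundary
regularity.

\begin{lemma}\label{LemEllipse}
Let $\D$ be a bounded pseudoconvex domain in $\C^n$ and $\ell>0$. Then
$-s_\ell$ is negative and plurisubharmonic on the open set
\[\D_\ell=\{z\in\C^n:z+w\ve\in\D\text{ for all } w\in[-\ell,0]\}.\]
\end{lemma}

\begin{proof}
For $c\geq0$, the inequality $s_\ell(z)>c$ says that the compact set
$\{z+w\ve:g_\ell(w)\leq c\}$ lies in $\D$. This is an open condition on $z$.
So $s_\ell$ is lower semicontinuous, and $\D_\ell=\{s_\ell>0\}$.

Let $z(\lambda)$, $|\lambda|\leq1$, be a closed complex affine disc in
$\D_\ell$. We must show that $s_\ell(z(0))$ is at least the mean of
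$s_\ell(z(\lambda))$ over the unit circle. On the circle this function is
positive and lower semicontinuous. Its mean is therefore the supremum of
$\re P(0)$ over all holomorphic polynomials $P$ with
\begin{equation}\label{EqnPoly}
0<\re P(\lambda)<s_\ell(z(\lambda))\quad\text{for }|\lambda|=1.
\end{equation}
Fix such a $P$. For $0\leq t\leq1$ and $y\in\mathbb{R}$ consider the analytic
discs
\[F_{t,y}(\lambda)=z(\lambda)+J_\ell\big(tP(\lambda)+iy\big)\ve,
\qquad|\lambda|\leq1.\]
The disc $F_{0,y}$ lies in $\D$, because $J_\ell(iy)\in[-\ell,0]$. For
$|\lambda|=1$, Lemma \ref{LemGreen} i. and \eqref{EqnPoly} give
\[g_\ell\big(J_\ell(tP(\lambda)+iy)\big)=t\re P(\lambda)<s_\ell(z(\lambda)).\]
Hence the boundary of every $F_{t,y}$ lies in $\D$. Since $\D$ is
pseudoconvex, the continuity principle, applied in the parameter $t$, shows
that every disc $F_{t,y}$ lies in $\D$.

In particular $F_{t,y}(0)\in\D$. The points $tP(0)+iy$ fill the strip
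$0\leq\re\xi\leq\re P(0)$. So $z(0)+w\ve\in\D$ whenever
$g_\ell(w)\leq\re P(0)$. This means that $s_\ell(z(0))>\re P(0)$, and the
lemma follows.
\end{proof}

Now let $V$ be a chart and $\ell_V=\min\{a,b\}/8$. Then
\begin{equation}\label{EqnRoom}
z+w\ve\in V\quad\text{for } z\in V'\text{ and }|w|\leq3\ell_V.
\end{equation}
If $t\geq0$ and both $z$ and $z+t\ve$ belong to $V$, then
\begin{equation}\label{EqnMonotone}
z+t\ve\in\D\ \Longrightarrow\ z\in\D.
\end{equation}
We will also consider the condition
\begin{equation}\label{EqnSlices}
\lim_{z\to p}d(z)=0\quad\text{for every } p\in b\D\cap V.
\end{equation}
It holds when $\varphi$ is continuous, because
$d(z)\leq\varphi(\hat z)-\re z_n$ on $\D\cap V$.

\begin{lemma}\label{LemLocal}
Let $V$ be a chart of a bounded pseudoconvex domain $\D$, let
$0<\ell\leq\ell_V$, and put $u_\ell=-\min\{1,s_\ell\}$ on $V'$.
\begin{itemize}
\item[i.] The function $u_\ell$ is plurisubharmonic on $\D\cap V'$, and
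\begin{equation}\label{EqnLocal}
\min\{1,d/\ell\}\leq-u_\ell\leq2\sqrt{d/\ell}\quad\text{on } V'.
\end{equation}
\item[ii.] If \eqref{EqnSlices} holds, then $u_\ell$ is continuous on $V'$.
\item[iii.] If $\varphi$ has modulus of continuity $\omega$, then for
$z,\zeta\in V'$
\[|u_\ell(z)-u_\ell(\zeta)|\leq
2\sqrt{\big(|z-\zeta|+\omega(|z-\zeta|)\big)/\ell}.\]
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{EqnRoom} and \eqref{EqnMonotone} we have $\D\cap V'\subset\D_\ell$.
So $u_\ell=\max\{-1,-s_\ell\}$ is plurisubharmonic there by
Lemma \ref{LemEllipse}. The upper bound in \eqref{EqnLocal} follows from
Lemma \ref{LemGreen} ii., since $g_\ell(0)=0$.

For the rest of the proof let $z\in V'$ satisfy $s_\ell(z)<1$, and choose $w$
with $g_\ell(w)=s_\ell(z)$ and $z+w\ve\notin\D$. By Lemma \ref{LemGreen} iii.
we have $|w|\leq2\ell$, and $|w+t|\leq\ell s_\ell(z)$ for some $t\in[0,\ell]$.
By \eqref{EqnMonotone}, $z+(w+t)\ve\notin\D$. Hence
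$d(z)\leq\ell s_\ell(z)$, which gives the lower bound in \eqref{EqnLocal}.

Assume \eqref{EqnSlices}. As $z+w\ve\in V\setminus\D$, we have
$d(\zeta+w\ve)\to0$ when $\zeta\to z$. Therefore
$\limsup_{\zeta\to z}s_\ell(\zeta)\leq g_\ell(w)=s_\ell(z)$. So
$\min\{1,s_\ell\}$ is upper semicontinuous. It is also lower semicontinuous,
and ii. follows.

For iii. let $t=|z-\zeta|+\omega(|z-\zeta|)$. We may assume $t\leq\ell$, since
$-1\leq u_\ell\leq0$. Then $\zeta+(w+t)\ve\in V$ and
\[\re(\zeta_n+w)+t\geq\re(z_n+w)+\omega(|z-\zeta|)
\geq\varphi\big(\zeta',\im(\zeta_n+w)\big).\]
So this point is not in $\D$, and
$s_\ell(\zeta)\leq g_\ell(w+t)\leq s_\ell(z)+2\sqrt{t/\ell}$. Thus
$u_\ell(z)-u_\ell(\zeta)\leq2\sqrt{t/\ell}$. The same inequality is trivial
when $s_\ell(z)\geq1$. Exchanging $z$ and $\zeta$ completes the proof.
\end{proof}

Functions $u_\ell$ from different charts need not be comparable. Their sums
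over a sparse sequence of lengths $\ell$, however, differ by a bounded amount,
and so they can be glued.

\begin{proposition}\label{PropGlue}
Let $\D$ be a bounded pseudoconvex domain. Let $V_1,\ldots,V_J$ be charts that
satisfy \eqref{EqnSlices}, with $b\D\subset V_1'\cup\cdots\cup V_J'$, and
denote by $d_j$ the function $d$ of the chart $V_j$. Let $t_0,t_1,\ldots$ be
positive numbers with $t_{k+1}\leq t_k/16$. Assume that for all $j$ and all
large $k$
\begin{equation}\label{EqnSparse}
d_j(z)\leq t_k/16\quad\text{whenever } z\in\D\cap V_j'
\text{ and }\delta(z)\leq t_{k+1}.
\end{equation}
Then $\D$ carries a negative continuous plurisubharmonic function $\varrho$
that satisfies \eqref{EqnRate} for some $C>0$ and $0<\theta<1$.
\end{proposition}

\begin{proof}
Choose an open set $V_0'\Subset\D$ and functions $\chi_j\in C_0^\infty(V_j')$,
$0\leq j\leq J$, such that $0\leq\chi_j\leq1$ and $\max_j\chi_j=1$ on
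$\overline\D$. Discarding finitely many $t_k$ and relabeling the rest affects
only the constant $C$. So we may assume that \eqref{EqnSparse} holds for all
$k$, that $t_0\leq\ell_{V_j}$ for $j\geq1$, and that $\delta\geq t_0$ on
$V_0'$. For $z\in\D$ let
\[\nu(z)=\#\{k\geq0:\delta(z)<t_k\}.\]
Then $\nu=0$ on $V_0'$, and $\nu=k+1$ where $t_{k+1}\leq\delta<t_k$.

We first approximate the truncations of $\nu$ by plurisubharmonic functions.
Let $u_{j,\ell}$ be the function of Lemma \ref{LemLocal} for the chart $V_j$.
For integers $m\geq1$ put $U_{0,m}=0$ on $V_0'$ and
\[U_{j,m}=\sum_{k=0}^{m-1}(1+u_{j,t_k})\quad\text{on }\D\cap V_j',
\quad1\leq j\leq J.\]
These functions are continuous and plurisubharmonic. Consider a point of
$\D\cap V_j'$ with $j\geq1$. If $k\geq\nu$, then $d_j\geq\delta\geq t_k$, so
$1+u_{j,t_k}=0$ by \eqref{EqnLocal}. If $k\leq\nu-2$, then
$\delta<t_{\nu-1}$ and \eqref{EqnSparse} give
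$d_j\leq t_{\nu-2}/16\leq16^{-(\nu-1-k)}t_k$. Hence
\[0\leq-u_{j,t_k}\leq2\cdot4^{-(\nu-1-k)},\]
and these bounds have sum at most $2/3$. For $k=\nu-1$ we use
$0\leq-u_{j,t_k}\leq1$. Altogether, for $0\leq j\leq J$,
\begin{equation}\label{EqnSums}
\min\{\nu,m\}-2\leq U_{j,m}\leq\min\{\nu,m\}\quad\text{on }\D\cap V_j'.
\end{equation}

Fix $A>0$ such that every $3\chi_j+A|z|^2$ is plurisubharmonic, and define on
$\D$
\[W_m(z)=\max\{U_{j,m}(z)+3\chi_j(z):z\in V_j'\}+A|z|^2.\]
By \eqref{EqnSums}, an entry with $\chi_j(z)=0$ is smaller than any entry with
$\chi_i(z)=1$. So the $j$th entry plays no role outside the support of
$\chi_j$, and $W_m$ is continuous and plurisubharmonic. Moreover
\begin{equation}\label{EqnTruncation}
|W_m-\min\{\n u,m\}|\leq C_0\quad\text{on }\D,
\end{equation}
with $C_0$ independent of $m$.

Next we join these functions with decreasing slopes. Fix an integer
$N\geq10(C_0+1)$. For $k\geq0$ let
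\[v_k=2^{-k}\left(\frac{3}{N}\big(W_{(k+1)N}-kN\big)-4\right),\qquad
G_k=\{z\in\D:\nu(z)\geq kN\}.\]
Thus $G_0=\D$, and $G_k=\{\delta<t_{kN-1}\}$ for $k\geq1$. By
\eqref{EqnTruncation},
\begin{equation}\label{EqnSlopes}
\big|2^kv_k+4-3\min\{\nu/N-k,1\}\big|\leq3C_0/N.
\end{equation}
In particular
\begin{equation}\label{EqnBounds}
v_k\leq-0.7\cdot2^{-k}\text{ on }\D,\qquad
v_k\geq-4.3\cdot2^{-k}\text{ on } G_k.
\end{equation}
Let $k\geq1$. Near a point of $\D\cap bG_k$ the function $\nu$ takes only the
values $kN-1$ and $kN$. Such a neighborhood lies in $G_{k-1}$, and there
\eqref{EqnSlopes} gives
\[v_k\leq-3.7\cdot2^{-k}<-2.6\cdot2^{-k}
\leq-2^{1-k}\left(1+\frac{3(C_0+1)}{N}\right)\leq v_{k-1}.\]
It follows that the locally finite maximum
\[\varrho(z)=\max\{v_k(z):z\in G_k\}\]
is continuous and plurisubharmonic on $\D$. By \eqref{EqnBounds},
\[0.7\cdot2^{-k}\leq-\varrho\leq4.3\cdot2^{-k}
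\quad\text{where } kN\leq\nu<(k+1)N.\]
This proves \eqref{EqnRate} with $\theta=2^{-1/N}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Part iii. is contained in Lemma \ref{LemLocal}. For ii. take charts
$V_1,\ldots,V_J$ as in the definition of $\omega$. They satisfy
\eqref{EqnSlices}. Let $z\in\D\cap V_j'$ with $\delta(z)\leq\ell_{V_j}$, and
let $p$ be a nearest boundary point. Then $p\in V_j\setminus\D$, so
$\varphi_j(\hat p)\leq\re p_n$. Therefore
\[d_j(z)\leq\varphi_j(\hat z)-\re z_n
\leq\omega(\delta(z))+\re p_n-\re z_n\leq\omega(\delta(z))+\delta(z).\]
The assumption on $t_k$ now gives \eqref{EqnSparse} for large $k$, and
Proposition \ref{PropGlue} proves ii. A sequence $t_k$ as in ii. always exists
because $\omega(t)\to0$. The resulting function $\varrho$ tends to zero at
$b\D$, which proves i.
\end{proof}

\begin{remark}
Corollary \ref{CorHolder} is iii. with $\omega(t)=Ct^{\alpha}$. The power rate
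is lost in the gluing, where the functions $d_j$ are compared through
$\delta$. We do not know whether every bounded pseudoconvex domain with
H\"older boundary has a global negative plurisubharmonic function with
$-\varrho\leq C\delta^{\gamma}$ for some $\gamma>0$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{ThmTaut}]
Assume that $\D$ is taut. We claim that every chart $V$ satisfies
\eqref{EqnSlices}. If not, there are $\ep>0$ and points
$z^k\to p\in b\D\cap V$ with $d(z^k)\geq\ep$. Put $T=\re p_n+3b/2$. Then $T>0$
and $p-T\ve\in\D\cap V$. Let
\[Q=\{w\in\C:\operatorname{dist}(w,[-T,0])<\ep\}.\]
After decreasing $\ep$ we may assume that $z^k+w\ve\in V$ for all $w\in Q$ and
all large $k$. Every $w\in Q$ has the form $w'-t$ with $|w'|<\ep$ and
$t\geq0$. So $z^k+w\ve\in\D$ by \eqref{EqnMonotone}. The maps
$w\mapsto z^k+w\ve$ from $Q$ into $\D$ converge to a map that sends $-T$ into
$\D$ and $0$ into $b\D$. Since $Q$ is conformally a disc, this contradicts
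tautness.

Now cover $b\D$ by finitely many sets $V_j'$. By \eqref{EqnSlices} and the
compactness of $\overline{V_j'}\subset V_j$,
\[\sup\{d_j(z):z\in\D\cap V_j',\ \delta(z)\leq t\}\to0\quad\text{as } t\to0.\]
We can therefore choose $t_k$ inductively so that Proposition \ref{PropGlue}
applies. Hence $\D$ is hyperconvex. The converse was noted before the
statement of the theorem.
\end{proof}

For Theorem \ref{ThmNeumann} we need products inside $\D$ whose width is
comparable to their distance from the boundary. In \cite{CS15} these come from
convexity or from smoothness. Here they come from the mean value inequality
for $s_\ell$.

\begin{proposition}\label{PropProduct}
Let $\D$, $V$, $\psi$, and $r$ be as in Theorem \ref{ThmNeumann} ii. Put
$\kappa=3^{2-2n}/4$ and
\[\Psi_t(z',w)=(z',\psi(z')-t+w).\]
For every $0<t\leq\ell_V$ there are $\ell\in(0,t]$, $\zeta\in\C^{n-1}$, and
$w_1\in\C$ with $|w_1|<2\ell$ such that
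\begin{itemize}
\item[i.] $\Psi_t$ is defined on the product
\[R=\{|z'-\zeta|<r/5\}\times\{|w+\ell/2|<\kappa\ell\}\]
and maps it into $\D$,
\item[ii.] $\Psi_t(\zeta,w_1+x)\notin\D$ for $0\leq x\leq\ell$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $B_r$ be the ball on which $\psi$ is defined, and $B_\rho$ the concentric
ball of radius $\rho$. Since $\varphi$ is continuous, $b\D\cap V$ is its
graph. So $F(z')=\Psi_t(z',0)$ maps $B_r$ into $\D\cap V'$, and
$0<d\circ F\leq t$. Let $\ell$ be the largest of the numbers
$t,t/2,t/4,\ldots$ for which the set
\[E=\{z'\in B_{r/5}:d(F(z'))\geq\ell\}\]
has at least half the volume of $B_{r/5}$.

By Lemma \ref{LemLocal}, the function $h=-u_\ell\circ F$ is positive and
superharmonic on $B_r$, and $h=1$ on $E$. If $z'\in B_{2r/5}$, then the ball
with center $z'$ and radius $3r/5$ lies in $B_r$ and contains $B_{r/5}$. The
mean value inequality on this ball gives
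\[s_\ell(F(z'))\geq h(z')\geq\frac12\,3^{2-2n}=2\kappa.\]
By Lemma \ref{LemGreen} iv., $g_\ell(w)<2\kappa$ when $|w+\ell/2|<\kappa\ell$.
Hence i. holds for every $\zeta\in B_{r/5}$.

By the choice of $\ell$ (or, if $\ell=t$, because $d\circ F\leq t$) there is
$\zeta\in B_{r/5}$ with $d(F(\zeta))<2\ell$. Choose $w_1$ with $|w_1|<2\ell$
and $F(\zeta)+w_1\ve\notin\D$. Then ii. follows from \eqref{EqnRoom} and
\eqref{EqnMonotone}.
\end{proof}

With these products in hand we follow the scheme of
\cite[Proposition 1]{CS15}.

\begin{proof}[Proof of Theorem \ref{ThmNeumann}]
We first reduce i. to ii. Take a chart with continuous $\varphi$ at a point of
$M$. The vector $\ve$ cannot be tangent to $M$ at every point of $M\cap V'$.
Otherwise $M$ would contain a segment parallel to $\ve$, and the graph of
$\varphi$ contains no such segment. Near a point where $\ve$ is not tangent,
$M$ is a graph $z_n=\psi(z')$, and ii. applies.

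We turn to ii. Below, $c$ and $C$ denote positive constants that depend only
on $n$. Fix $0<t\leq\ell_V$ and take $\ell,\zeta,w_1$, and $R$ from
Proposition \ref{PropProduct}. Let
\[f(w)=\ell\,\big((w-w_1)(w-w_1-\ell/2)(w-w_1-\ell)\big)^{-2/3}.\]
The three exponents add up to $-2$, so $f$ has a single valued holomorphic
branch off the segment $[w_1,w_1+\ell]$. The function $|f|^2$ is integrable
over $\C$, and by scaling its integral is an absolute constant. The segment
lies within distance $4\ell$ of $-\ell/2$. Hence
\begin{equation}\label{EqnPeak}
|f(-\ell/2)|\geq\frac{1}{16\ell}.
\end{equation}
By Proposition \ref{PropProduct} ii., $f$ defines a square integrable
holomorphic function on the whole slice $\D\cap\{z'=\zeta\}$. We apply the
Ohsawa--Takegoshi theorem \cite{OT87} $n-1$ times and obtain a holomorphic
function $f_t$ on $\D$ with
\begin{equation}\label{EqnExtension}
f_t(\Psi_t(\zeta,-\ell/2))=f(-\ell/2),\qquad
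\|f_t\|_{\D}\leq C\tau_{\D}^{n-1}.
\end{equation}
Here and below, a subscript indicates the set on which the $L^2$ norm is
taken.

Put $\gamma=d\zb_1\wedge\cdots\wedge d\zb_q$ and $\alpha_t=f_t\gamma$. The form
$\alpha_t$ is $\dbar$-closed, so $S=\dbar^*N_q$ satisfies
$\dbar S\alpha_t=\alpha_t$. Since $q\leq n-1$, we have
$\Psi_t^*\gamma=\gamma$. Thus the form $v=\Psi_t^*(S\alpha_t)$ satisfies
\[\dbar v=(f_t\circ\Psi_t)\gamma\quad\text{on } R.\]
The map $\Psi_t$ preserves volume, and pulling back by it increases the length
of a form by a factor of at most $1+L$. So, with $E_t=\Psi_t(R)$,
\[\|v\|_R\leq(1+L)\|S\alpha_t\|_{E_t}.\]

Fix smooth radial functions $\chi$ and $\eta$ with integral $1$, compactly
supported in the unit balls of $\C^{n-1}$ and $\C$ respectively. The form
\[\Phi=\chi\left(\frac{5(z'-\zeta)}{r}\right)
\eta\left(\frac{w+\ell/2}{\kappa\ell}\right)\gamma\]
has compact support in $R$. Let $\vartheta$ be the formal adjoint of $\dbar$.
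Since $\gamma$ does not contain $d\overline{w}$, no derivative of $\eta$ occurs
in $\vartheta\Phi$. Hence $\|\vartheta\Phi\|_R\leq Cr^{n-2}\ell$. By the mean
value property of $f_t\circ\Psi_t$ and integration by parts,
\[(r/5)^{2n-2}(\kappa\ell)^2|f(-\ell/2)|=|\langle\dbar v,\Phi\rangle|
=|\langle v,\vartheta\Phi\rangle|\leq Cr^{n-2}\ell\,\|v\|_R.\]
Together with \eqref{EqnPeak} this gives
\begin{equation}\label{EqnMass}
\|S\alpha_t\|_{E_t}\geq\frac{c\,r^n}{1+L}.
\end{equation}

Now let $t\to0$. The volume of $E_t$ tends to zero because $\ell\leq t$. If
$K$ is a compact operator from $(0,q)$-forms to $(0,q-1)$-forms, then the
forms $K\alpha_t$ lie in a compact subset of $L^2$. Therefore
$\|K\alpha_t\|_{E_t}\to0$. From \eqref{EqnExtension} and \eqref{EqnMass} we
conclude that
\[\|S-K\|\geq\limsup_{t\to0}\frac{\|(S-K)\alpha_t\|_{E_t}}{\|\alpha_t\|_{\D}}
\geq\frac{c\,r^n}{(1+L)\tau_{\D}^{n-1}}.\]
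So the same lower bound holds for $\|S\|_e$. Finally, $S^*S=N_qP_q$, where
$P_q=\dbar\dbar^*N_q$ is the orthogonal projection onto the $\dbar$-closed
forms. The identity $\|S\|_e^2=\|S^*S\|_e$ (see \cite[Lemma 1]{CS15}) gives
$\|N_q\|_e\geq\|S\|_e^2$, which completes the proof.
\end{proof}

\end{document}
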